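\documentclass[10pt]{amsart}
\usepackage[left=1.25in,right=1.25in,top=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\bs}[1]{\boldsymbol{#1}}
\newcommand{\J}{\mathcal{J}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\wt}{wt}

\title[Beyond the BCH redundancy via subsampled quadratures]{Codes and orthogonal arrays beyond the BCH redundancy via subsampled quadratures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how few points of a tensor grid of Gauss--Chebyshev points in $n$ variables can reproduce the full quadrature rule on every function of $t$ variables. Such sub-grids are orthogonal arrays, and the linear ones are the duals of codes with minimum distance greater than $t$. With $q$ points in each direction, BCH codes give sub-grids of size $O(n^{\lceil (1-1/q)(t-1)\rceil})$. Whether the coefficient $1-1/q$ of $t$ can be lowered for some $q$ is a long-standing question. We show that it can: $3/4$ may be replaced by $2/3$ for $q=4$, and $7/8$ by $6/7$ for $q=8$. The codes are explicit, linear and efficiently decodable. The coefficient $2/3$ is also attained by qubit stabilizer codes. We do not determine the optimal coefficient, which is at least $1/2$.
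\end{abstract}

\section{Introduction}

Many computations call for a small subset of a product grid that is exactly uniform on every choice of a few coordinates. Statisticians call such a set an orthogonal array \cite{HSS,Rao}, and computer scientists call it a $t$-wise independent sample space \cite{ABI}. In numerical integration it is used to thin a tensor-product rule without lowering its degree \cite{Dillon,Kuperberg,Victoir}. The best general constructions come from error-correcting codes, because the dual of a linear code with minimum distance greater than $t$ is uniform on every $t$ coordinates.

The difficulty is to control the size when the number $n$ of coordinates is large. Let $r_q(n,t)$ be the least redundancy of a linear code over $\F_q$ with length $n$ and minimum distance greater than $t$, and put
\[
  \rho_q(t)=\limsup_{n\to\infty}\frac{r_q(n,t)}{\log_q n}.
\]
The smallest linear array then has at most $n^{\rho_q(t)+o(1)}$ points. The sphere-packing bound and the BCH codes of 1959--1961 \cite{BC,GZ,Hocquenghem} give
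\begin{equation}\label{eq:classical}
  \Bigl\lfloor \frac t2\Bigr\rfloor\;\le\;\rho_q(t)\;\le\;\Bigl\lceil \frac{q-1}{q}\,(t-1)\Bigr\rceil .
\end{equation}
The two sides agree for $q=2$. For larger alphabets they differ by a multiple of $t$, and the basic question is whether BCH codes still have the right leading term:
\begin{equation}\label{eq:question}
  \text{for fixed } q,\ \text{is }\ \rho_q(t)=\Bigl(1-\frac1q+o(1)\Bigr)t\ \text{ as } t\to\infty\,?
\end{equation}

Earlier improvements of \eqref{eq:classical} concern distances that are small, either absolutely or compared with $q$. Quaternary codes of distance five with $\rho_4(4)=2$ have been known since the 1970s \cite{DZ}, and there are further results for distances four, five and six \cite{Dumer}. Yekhanin and Dumer \cite{YD} obtained the exponent $t-2+1/(t-1)$ over fields that are large compared with $t$, and they record that BCH codes had previously been surpassed only at those three distances. To our knowledge, the coefficient $1-1/q$ has not been lowered for any $q$, even by nonlinear codes. For qubit stabilizer codes, the best coefficient we know of is $3/4$, inherited from quaternary BCH codes \cite{AKS,CRSS,GB}.

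A related subsampling problem appears in the work of Guo, Narayan, Zhou and Chen \cite{GNZC}, which extends that of Tang and Iaccarino \cite{TI}. They regard a tensor Gauss rule as an orthogonal matrix and keep only a few of its rows. Two properties of the one-dimensional rule make this possible: it is \emph{exact}, and the resulting matrix is \emph{flat}. Their rows are random, and the outcome is an approximate isometry on sparse vectors. An orthogonal array is a choice of rows that keeps all low-order columns exactly orthonormal (Lemma \ref{lem:array}), so we must choose the rows algebraically. We use an equal-weight rule in a finite field, which has two analogous properties. Flatness spreads every nonzero symbol over exactly $q/2$ nodes. Exactness then makes a fixed proportion of the moments of these nodes vanish, and those moments need no parity checks.

The main result, Theorem \ref{thm:main}, answers \eqref{eq:question} in the negative for $q=4$ and $q=8$. Together with Theorem \ref{thm:quantum}, it gives the following for every $t\ge3$.
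\begin{itemize}
  \item $\rho_4(t)\le\lceil\frac23(t-1)\rceil$. For every $n\ge t$ there is an array of strength $t$ on four symbols with at most $(12n)^{\lceil 2(t-1)/3\rceil}$ points.
  \item $\rho_8(t)\le\lceil\frac67(t-1)\rceil$. For every $n\ge t$ there is such an array on eight symbols with at most $(56n)^{\lceil 6(t-1)/7\rceil}$ points.
  \item For $n=(4^m-1)/3$ and $2^m>2t$, there is an $[[n,k]]$ qubit stabilizer code with distance greater than $t$ and $n-k\le\lceil\frac13(2t-1)\rceil\log_2(3n+1)$.
\end{itemize}
These bounds do not reach the sphere-packing coefficient $1/2$. They also leave \eqref{eq:question} open for the other nonbinary alphabets.

The coding-theoretic tools are classical. Spreading a symbol over $q/2$ nodes is concatenation with the binary simplex code. That a binary cyclic code of composite length decomposes into concatenated codes goes back to Berlekamp and Justesen \cite{BJ} and Jensen \cite{Jensen}. Berlekamp's negacyclic codes \cite{Berlekamp} already use a symmetry of the error locators to dispose of power sums. For $q=t=4$ we recover the exponent of \cite{DZ}. Our contribution is to combine these tools so that the number of checks falls by a constant factor as $t$ grows.

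Section \ref{sec:setup} relates sub-grids, arrays and codes. Section \ref{sec:method} gives the construction and Section \ref{sec:analysis} its analysis. Section \ref{sec:examples} contains examples, and Section \ref{sec:conclusion} concludes. The remaining proofs are in the Appendix.

\section{The setup}\label{sec:setup}

Throughout, $q$ is a prime power and $1\le t\le n$. The weight $\wt(\bs e)$ of $\bs e\in\F_q^n$ is its number of nonzero entries. The redundancy of a linear code is its codimension. Table \ref{tab:notation} collects the notation.

\begin{table}[ht]
\centering\small
\begin{tabular}{@{}cl@{}}\toprule
Symbol(s) & \\ \midrule
$n,\ i$ & Number of variables (code length), index $1\le i\le n$\\
$q,\ t$ & Number of points per direction (alphabet size), strength\\
$Y,\ M$ & Sub-grid and its cardinality\\
$F,\ x_i$ & The field $\F_{q^m}$, and the element of $F^*$ attached to coordinate $i$\\
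$N(c),\ S(\bs e)$ & Nodes attached to a symbol $c$ and to a vector $\bs e$\\
$I,\ \J(I)$ & Window of exponents, and the exponents that need a check\\
$\bs H$ & Parity-check matrix\\ \bottomrule
\end{tabular}
\caption{Summary of notation.}\label{tab:notation}
\end{table}

\subsection{Tensor grid of Gaussian points}
Let $\mu$ be the Chebyshev probability measure on $[-1,1]$, with orthonormal polynomials $\varphi_0,\varphi_1,\dots$. Its $q$-point Gauss rule has equal weights $1/q$ and is exact up to degree $2q-1$. We label the nodes $z_a$ by the elements $a\in\F_q$, in any order. Exactness shows that the matrix
\[
  \bigl(q^{-1/2}\varphi_k(z_a)\bigr)_{a\in\F_q,\ 0\le k<q}
\]
is orthogonal, and hence so is its $n$-fold tensor power \cite{GNZC,TI}. The rows of the tensor power correspond to the grid points $\bs z_{\bs y}=(z_{y_1},\dots,z_{y_n})$ with $\bs y\in\F_q^n$. Its columns correspond to the products $\phi_{\bs k}(\bs z)=\prod_i\varphi_{k_i}(z_i)$.

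\begin{definition}
A nonempty set $Y\subset\F_q^n$ is an \emph{orthogonal array of strength $t$} if its projection onto any $t$ coordinates takes each value in $\F_q^t$ equally often.
\end{definition}

Let $\Lambda$ be the set of $\bs k\in\{0,\dots,q-1\}^n$ with at most $t/2$ nonzero entries. For a set $Y$ with $M$ elements, define the subsampled matrix
\[
  \bs D=\bigl(M^{-1/2}\phi_{\bs k}(\bs z_{\bs y})\bigr)_{\bs y\in Y,\ \bs k\in\Lambda}.
\]

\begin{lemma}\label{lem:array}
If $Y$ is an orthogonal array of strength $t$, then
\begin{equation}\label{eq:cubature}
  \frac1M\sum_{\bs y\in Y}f(\bs z_{\bs y})=\int f\,d\mu^{\otimes n}
\end{equation}
for every polynomial $f$ that depends on at most $t$ variables and has degree at most $2q-1$ in each. Moreover, $\bs D^T\bs D$ is the identity. Conversely, if $t$ is even and $\bs D^T\bs D$ is the identity, then $Y$ is an orthogonal array of strength $t$.
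\end{lemma}

\subsection{Parity-check matrices}
The following standard fact \cite{HSS,MS} reduces the choice of rows to linear algebra.

\begin{lemma}\label{lem:dual}
Let $\bs H$ be an $r\times n$ matrix over $\F_q$ in which any $t$ columns are linearly independent. Then $\ker\bs H$ is a code with minimum distance greater than $t$ and redundancy at most $r$. The row space of $\bs H$ is an orthogonal array of strength $t$ with at most $q^r$ points.
\end{lemma}

The benchmark is the extended BCH code. Its checks are $\sum_ie_ix_i^j=0$ for $0\le j<t$, where the $x_i$ are distinct elements of $\F_{q^m}$. The checks with $j$ a positive multiple of $q$ follow from the others, which gives the next bound.

\begin{theorem}[BCH codes \cite{GZ,MS}]\label{thm:bch}
If $t\le n\le q^m$, then $r_q(n,t)\le 1+m\lceil\frac{q-1}{q}(t-1)\rceil$.
\end{theorem}

For quantum codes we use the Hermitian product $\sum_iu_iv_i^2$ on $\F_4^n$.

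\begin{theorem}[\cite{CRSS}]\label{thm:crss}
Let $\bs H$ be a matrix of rank $r$ over $\F_4$ with $n$ columns, any $t$ of which are linearly independent. If the Hermitian product vanishes identically on the row space of $\bs H$, then there is a pure $[[n,n-2r]]$ qubit stabilizer code with distance greater than $t$.
\end{theorem}

\section{Algebraic sampling of Gaussian quadrature points}\label{sec:method}

From now on $q=2^s$ with $s\ge2$.

\subsection{An equal-weight rule in a finite field}
The Gauss--Chebyshev rule comes from the equal-weight rule at equally spaced points of the circle. Its counterpart in $\F_q$ has as nodes the $(q-1)$th roots of unity, that is, the elements of $\F_q^*$. Since $q-1$ is odd, for every integer $k$ we have
\begin{equation}\label{eq:rule}
  \sum_{\gamma\in\F_q^*}\gamma^k=
  \begin{cases}1,& q-1\mid k,\\ 0,&\text{otherwise.}\end{cases}
\end{equation}
This is the discrete orthogonality relation for the monomials on these nodes.

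\subsection{Flat vectors from the quadrature rule}
Let $\tr(c)=c+c^2+c^4+\dots+c^{q/2}$ be the trace from $\F_q$ onto $\F_2$. To each symbol $c\in\F_q$ we attach the set of nodes
\[
  N(c)=\{\gamma\in\F_q^*:\ \tr(c/\gamma)=1\}.
\]
Call an integer $j$ \emph{active} if $j\equiv2^a\pmod{q-1}$ for some $0\le a<s$. These $s$ residues are distinct, and they form a subgroup of the units modulo $q-1$. Thus $j$ is active if and only if $2j$ is, and $0$ is not active. The active residues are $1,2$ for $q=4$, and $1,2,4$ for $q=8$.

\begin{lemma}\label{lem:local}
Let $c\in\F_q$ and $j\in\mathbb Z$.
\begin{enumerate}
\item[(A)] \emph{(Flatness)} The set $N(0)$ is empty, and $|N(c)|=q/2$ for $c\neq0$.
\item[(B)] \emph{(Exactness)} The sum $\sum_{\gamma\in N(c)}\gamma^j$ is zero if $j$ is not active. It equals $c$ if $j\equiv1\pmod{q-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $c\ne0$, the quotient $c/\gamma$ runs once through $\F_q^*$. Exactly $q/2$ elements of $\F_q$ have trace one, and all of them are nonzero. This gives (A). Since the trace takes only the values $0$ and $1$,
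\[
  \sum_{\gamma\in N(c)}\gamma^j=\sum_{\gamma\in\F_q^*}\tr(c/\gamma)\,\gamma^j
  =\sum_{a=0}^{s-1}c^{2^a}\sum_{\gamma\in\F_q^*}\gamma^{j-2^a}.
\]
Now (B) follows from \eqref{eq:rule}.
\end{proof}

\subsection{Choosing the sub-grid}\label{sec:algorithm}
Every nonzero integer is uniquely of the form $2^uj$ with $u\ge0$ and $j$ odd. We call $j$, which may be negative, its \emph{odd part}. Given $n$ and $t$, the construction is as follows.
\begin{enumerate}
\item Take the least $m$ with $n\le(q^m-1)/(q-1)$, and let $F=\F_{q^m}$. Choose $x_1,\dots,x_n\in F^*$ in distinct cosets of $\F_q^*$. For example, take $x_i=g^{i-1}$ with $g$ a generator of $F^*$.
\item Choose a window $I$ of $qt/2$ consecutive integers. Let $\J=\J(I)$ be the set of odd parts of the active elements of $I$.
\item For $j\in\J$, put $j^*=2^bj$, where $0\le b<s$ is chosen so that $j^*\equiv1\pmod{q-1}$.
\item Form the array $(x_i^{j^*})_{j\in\J,\,1\le i\le n}$. Expand each entry as a column of length $m$ in a basis of $F$ over $\F_q$. This gives an $m|\J|\times n$ matrix $\bs H$ over $\F_q$.
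\item Keep the grid points $\bs z_{\bs y}$ with $\bs y$ in the row space $Y$ of $\bs H$.
\end{enumerate}
Every $\F_q$-linear functional on $F$ has the form $x\mapsto\Tr(ax)$, where $\Tr$ is the trace from $F$ to $\F_q$. Therefore
\begin{equation}\label{eq:Y}
  Y=\Bigl\{\Bigl(\Tr\sum_{j\in\J}a_jx_i^{j^*}\Bigr)_{i=1}^n:\ a_j\in F\Bigr\},
\end{equation}
and the full grid is never needed.

\section{Analysis of the subsampling}\label{sec:analysis}

We first show that any $t$ columns of $\bs H$ are independent, whichever window is used. We then choose the window so that $\J$ is small.

\subsection{Discrete moments}
To a vector $\bs e\in\F_q^n$ we attach a subset of $F^*$ and its moments,
\[
  S(\bs e)=\{\gamma x_i:\ 1\le i\le n,\ \gamma\in N(e_i)\},\qquad
  p_j(\bs e)=\sum_{y\in S(\bs e)}y^j\quad(j\in\mathbb Z).
\]
The products $\gamma x_i$ are distinct because the $x_i$ lie in distinct cosets. Hence Lemma \ref{lem:local}(A) gives
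\begin{equation}\label{eq:size}
  |S(\bs e)|=\frac q2\,\wt(\bs e).
\end{equation}

\begin{lemma}\label{lem:moments}
The vector $\bs H\bs e$ determines $p_j(\bs e)$ for every $j\in I$. If $\bs H\bs e=0$, all of these moments vanish.
\end{lemma}

\begin{proof}
We have $p_j(\bs e)=\sum_ix_i^j\sum_{\gamma\in N(e_i)}\gamma^j$. By Lemma \ref{lem:local}(B),
\begin{equation}\label{eq:moments}
  p_j(\bs e)=0\quad\text{if $j$ is not active},\qquad
  p_j(\bs e)=\sum_{i=1}^ne_ix_i^j\quad\text{if } j\equiv1\ (\mathrm{mod}\ q-1).
\end{equation}
In particular, $\bs H\bs e$ lists the coordinates of the moments $p_{j^*}(\bs e)$ for $j\in\J$. Since $F$ has characteristic two, we also have $p_{2j}(\bs e)=p_j(\bs e)^2$ for every $j$.

Let $k\in I$. If $k$ is not active, then $p_k(\bs e)=0$ by \eqref{eq:moments}. This includes the case $k=0$. Otherwise $k=2^uj$ with $j\in\J$, and with $j^*=2^bj$ we have
\[
  p_j(\bs e)^{2^b}=p_{j^*}(\bs e),\qquad p_k(\bs e)=p_j(\bs e)^{2^u}.
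\]
Squaring is a bijection of $F$ that fixes $0$, so both claims follow.
\end{proof}

\begin{proposition}\label{prop:independent}
Any $t$ columns of $\bs H$ are linearly independent over $\F_q$.
\end{proposition}

\begin{proof}
Suppose that $\bs H\bs e=0$ and $1\le\wt(\bs e)\le t$. By \eqref{eq:size}, the number $\nu=|S(\bs e)|$ satisfies $1\le\nu\le qt/2=|I|$. Let $j_0$ be the least element of $I$. Lemma \ref{lem:moments} gives
\[
  \sum_{y\in S(\bs e)}y^{\ell}\cdot y^{j_0}=0,\qquad \ell=0,\dots,\nu-1.
\]
The Vandermonde matrix $(y^\ell)$ is invertible, since the elements of $S(\bs e)$ are distinct. Hence $y^{j_0}=0$ for every $y\in S(\bs e)$. This is impossible because $S(\bs e)\subset F^*$.
\end{proof}

\subsection{Counting the checks}
The window has $qt/2$ elements. Half of them are odd, and a proportion $s/(q-1)$ of those are active. For a window containing zero, this gives
\begin{equation}\label{eq:density}
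  |\J|=\frac{sq}{4(q-1)}\,t+O_q(1).
\end{equation}
The coefficient equals $2/3$ for $q=4$ and $6/7$ for $q=8$. The next lemma, proved in the Appendix, gives precise counts.

\begin{lemma}\label{lem:count}
Let $t\ge3$.
\begin{enumerate}
\item[(A)] If $q=4$ and $I=\{-4,\dots,2t-5\}$, then $|\J|=\lceil 2(t-1)/3\rceil$.
\item[(B)] If $q=8$ and $I=\{-12,\dots,4t-13\}$, then $|\J|\le\lceil 6(t-1)/7\rceil$.
\item[(C)] If $q=4$ and $I=\{1,\dots,2t\}$, then $|\J|=\lceil (2t-1)/3\rceil$.
\end{enumerate}
\end{lemma}

\subsection{Arrays and codes}
We can now state the main result. The estimates are not asymptotic, so $t$ may grow with $n$.

\begin{theorem}\label{thm:main}
Let $q\in\{4,8\}$ and $3\le t\le n$, and put
\[
  \kappa=\Bigl\lceil\frac{q-2}{q-1}\,(t-1)\Bigr\rceil .
\]
Apply the construction of Section \ref{sec:algorithm} with the window of Lemma \ref{lem:count}(A) if $q=4$, or that of Lemma \ref{lem:count}(B) if $q=8$.
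\begin{enumerate}
\item[(i)] The linear code $\ker\bs H\subset\F_q^n$ has minimum distance greater than $t$. Its redundancy is at most $m\kappa$, and $m\le\log_q\bigl(q(q-1)n\bigr)$.
\item[(ii)] The set $Y$ is an orthogonal array of strength $t$ with
\[
  M\le\bigl(q(q-1)n\bigr)^{\kappa}
\]
points. In particular, \eqref{eq:cubature} holds and $\bs D$ has orthonormal columns.
\item[(iii)] Every error $\bs e$ with $\wt(\bs e)\le t/2$ can be computed from $\bs H\bs e$ in time polynomial in $n$.
\end{enumerate}
Consequently $\rho_q(t)\le\kappa$, and
\[
  \limsup_{t\to\infty}\frac{\rho_4(t)}t\le\frac23<\frac34,\qquad
  \limsup_{t\to\infty}\frac{\rho_8(t)}t\le\frac67<\frac78 .
\]
\end{theorem}

The proof is in Appendix \ref{app:main}. To compare with Theorem \ref{thm:bch}, put $u=t-1$. Our exponent is $u-\lfloor u/(q-1)\rfloor$, and the BCH exponent is $u-\lfloor u/q\rfloor$. Ours is therefore never larger.
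\begin{itemize}
\item For $q=4$ it is strictly smaller when $t=4,7,8$ and for all $t\ge10$. The difference is $t/12+O(1)$.
\item For $q=8$ it is strictly smaller for all $t\ge50$, and for several smaller values starting with $t=8$. The difference is $t/56+O(1)$.
\end{itemize}

With a window of positive exponents, the row space is also self-orthogonal. This yields quantum codes.

\begin{theorem}\label{thm:quantum}
Let $t\ge3$, let $2^m>2t$, and put $n=(4^m-1)/3$. There is an explicit pure $[[n,k]]$ qubit stabilizer code with distance greater than $t$ and
\[
  n-k\le\Bigl\lceil\frac{2t-1}{3}\Bigr\rceil\log_2(3n+1).
\]
\end{theorem}

The proof is in Appendix \ref{app:quantum}. For fixed $t$ and large $n$, the quantum BCH codes of \cite{AKS,GB} have $n-k=(\frac34t+O(1))\log_2n$. The quantum Hamming bound for pure codes requires $n-k\ge\lfloor t/2\rfloor\log_2n-O_t(1)$.

\begin{remark}
Proposition \ref{prop:independent} holds for every $q=2^s$ with $s\ge2$. For $q\ge16$, however, the coefficient in \eqref{eq:density} exceeds one, so the construction is worse than BCH codes.
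\end{remark}

\section{Numerical examples}\label{sec:examples}

The numbers in this section are exact counts, which can be checked by hand.

\subsection{Four points in each direction}
Write $\F_4=\{0,1,\omega,\omega^2\}$. Then $N(c)=\{\omega c,\omega^2c\}$ for $c\ne0$. These two nodes have equal cubes, so all moments whose order is divisible by three vanish.

Take $t=7$, so that $I=\{-4,\dots,9\}$. The moments of orders $-3,0,3,6,9$ vanish automatically. The orders $-2,-4$ follow from $-1$ by squaring, and $2,4,8$ follow from $1$. Thus $\J=\{-1,1,5,7\}$, and the code is defined by four equations in $F$:
\[
  \sum_ie_ix_i^{-2}=\sum_ie_ix_i=\sum_ie_ix_i^{10}=\sum_ie_ix_i^{7}=0.
\]
Its minimum distance is at least $8$. For $m=10$ it has length $349525$ and redundancy at most $40$, whereas Theorem \ref{thm:bch} gives $51$. Table \ref{tab:four} compares the exponents for other values of $t$.

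\begin{table}[ht]
\centering\small
\begin{tabular}{@{}lcccccccc@{}}\toprule
Strength $t$ & 6&7&8&9&10&13&25&49\\ \midrule
BCH exponent & 4&5&6&6&7&9&18&36\\
Theorem \ref{thm:main} & 4&4&5&6&6&8&16&32\\
Sphere-packing lower bound & 3&3&4&4&5&6&12&24\\ \bottomrule
\end{tabular}
\caption{Bounds for $\rho_4(t)$.}\label{tab:four}
\end{table}

\subsection{Eight points in each direction}
Take $t=12$, so that $I=\{-12,\dots,35\}$. Then
\[
  \J=\{-5,-3,1,9,11,15,23,25,29\}.
\]
Hence $\rho_8(12)\le9$, while the BCH exponent is $10$. This example also shows that the inequality in Lemma \ref{lem:count}(B) can be strict. For $t=113$ the two exponents are $96$ and $98$.

\section{Conclusion}\label{sec:conclusion}
We selected rows of the orthogonal matrix of a tensor Gauss--Chebyshev rule by means of a second equal-weight rule in a finite field. Exactness of that rule removes some of the parity checks, and flatness limits how many moments must be controlled. On four and eight symbols the saving is a constant factor, so BCH codes do not have the optimal leading term over these alphabets. The same saving holds for orthogonal arrays and, on four symbols, for qubit stabilizer codes. For $q=4$ the true coefficient lies between $1/2$ and $2/3$. Its value remains open, as does \eqref{eq:question} for the other nonbinary alphabets.

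\appendix
\section{Proofs}

\subsection{Proof of Lemmas \ref{lem:array} and \ref{lem:dual}}
Let $Y$ have strength $t$. A function of at most $t$ coordinates has the same average over $Y$ as over the full grid. Exactness of the tensor Gauss rule then gives \eqref{eq:cubature}. For $\bs k,\bs k'\in\Lambda$, the product $\phi_{\bs k}\phi_{\bs k'}$ depends on at most $t$ variables and has degree at most $2q-2$ in each. Applying \eqref{eq:cubature} to it shows that $\bs D^T\bs D$ is the identity.

For the converse, let $t$ be even, and let $\bs k\in\{0,\dots,q-1\}^n$ be nonzero with at most $t$ nonzero entries. Write $\bs k=\bs k'+\bs k''$, where $\bs k',\bs k''\in\Lambda$ have disjoint supports. Then $\bs k'\ne\bs k''$ and $\phi_{\bs k}=\phi_{\bs k'}\phi_{\bs k''}$. So $\phi_{\bs k}$ has average zero over $Y$, as it does over the full grid. The $\phi_{\bs k}$ supported in a given set of $t$ coordinates span all functions of those coordinates on the grid. Hence $Y$ has strength $t$.

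In Lemma \ref{lem:dual}, independence of the columns says precisely that $\ker\bs H$ has no nonzero vector of weight at most $t$. It also says that the projection of the row space onto any $t$ coordinates is surjective. The fibers of a surjective linear map have equal size, so the row space has strength $t$. \qed

\subsection{Proof of Lemma \ref{lem:count}}
Each of the three windows contains the odd part of each of its nonzero elements. So $\J$ is the set of odd active elements of $I$.

(A) An odd integer is active when it is congruent to $1$ or $5$ modulo $6$. The only negative one in the window is $-1$. Thus
\[
  |\J|=1+\#\{1\le j\le2t-5:\ j\equiv1,5\ (\mathrm{mod}\ 6)\}.
\]
For $t=3,4,5$ this equals $2,2,3$, and so does $\lceil2(t-1)/3\rceil$. Both expressions increase by $2$ when $t$ increases by $3$.

(B) An odd integer is active when it is congruent to $1$, $9$ or $11$ modulo $14$. The negative ones in the window are $-3$ and $-5$. Thus
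\[
  |\J|=2+\#\{1\le j\le4t-13:\ j\equiv1,9,11\ (\mathrm{mod}\ 14)\}.
\]
For $t=3,\dots,9$ this equals $2,3,3,5,6,6,7$, while $\lceil6(t-1)/7\rceil$ equals $2,3,4,5,6,6,7$. Both expressions increase by $6$ when $t$ increases by $7$.

(C) The window contains $t$ odd integers, of which $\lfloor(t+1)/3\rfloor$ are divisible by three. Hence $|\J|=t-\lfloor(t+1)/3\rfloor=\lceil(2t-1)/3\rceil$. \qed

\subsection{Proof of Theorem \ref{thm:main}}\label{app:main}
By Lemma \ref{lem:count}, the matrix $\bs H$ has at most $m\kappa$ rows. By Proposition \ref{prop:independent}, any $t$ of its columns are independent. Minimality of $m$ gives $(q^{m-1}-1)/(q-1)<n$, and therefore $q^m\le q(q-1)n$. Parts (i) and (ii) now follow from Lemmas \ref{lem:dual} and \ref{lem:array}. Dividing the redundancy by $\log_qn$ and letting $n\to\infty$ gives $\rho_q(t)\le\kappa$.

For (iii), the proof of Lemma \ref{lem:moments} computes the moments $p_j=p_j(\bs e)$, $j\in I$, from $\bs H\bs e$ by squarings and square roots. If they all vanish, then $\bs e=0$ by the argument of Proposition \ref{prop:independent}. Otherwise let $\nu=|S(\bs e)|$. By \eqref{eq:size}, $2\nu\le qt/2=|I|$.

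The moments satisfy the linear recurrence with characteristic polynomial
\[
  P(T)=\prod_{y\in S(\bs e)}(T-y).
\]
With $j_0=\min I$, the Hankel matrix $(p_{j_0+a+b})_{0\le a,b<\nu}$ equals $V\operatorname{diag}(y^{j_0})V^T$, where $V=(y^a)$ is the Vandermonde matrix of $S(\bs e)$. It is therefore invertible. It follows that no shorter recurrence holds on the window, and that the recurrence of order $\nu$ is unique. The Berlekamp--Massey algorithm \cite{Berlekamp,Massey} thus returns $P$.

Evaluating $P$ at the $(q-1)n$ points $\gamma x_i$ identifies each set $N(e_i)$. Finally, $e_i=\sum_{\gamma\in N(e_i)}\gamma$ by Lemma \ref{lem:local}(B). All of this takes polynomially many operations in a field with $O(n)$ elements. \qed

\subsection{Proof of Theorem \ref{thm:quantum}}\label{app:quantum}
Use $q=4$ and the window of Lemma \ref{lem:count}(C). Since $n=(4^m-1)/3$, the $x_i$ represent all cosets of $\F_4^*$ in $F^*$. The matrix $\bs H$ has rank at most $m\lceil(2t-1)/3\rceil$, and $2m=\log_2(3n+1)$. By Proposition \ref{prop:independent} and Theorem \ref{thm:crss}, it remains to show that the Hermitian product vanishes on $Y$.

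By \eqref{eq:Y}, it suffices to consider
\[
  u(x)=\Tr(ax^{j^*}),\qquad v(x)=\Tr(bx^{\ell^*}),\qquad a,b\in F,\quad j,\ell\in\J.
\]
Since $j^*\equiv\ell^*\equiv1\pmod3$, we have $u(\gamma x)=\gamma u(x)$ and $v(\gamma x)=\gamma v(x)$ for $\gamma\in\F_4^*$. So $uv^2$ is constant on each coset. Each coset has three elements, and $3=1$ in $F$. Hence
\[
  \sum_{i=1}^nu(x_i)v(x_i)^2=\sum_{x\in F^*}u(x)v(x)^2 .
\]
Expanding the traces writes the right side as a linear combination of sums $\sum_{x\in F^*}x^E$ with $E=2^\alpha j+2^\beta\ell$ and $\alpha,\beta\ge0$. Such a sum vanishes unless $2^{2m}-1$ divides $E$.

Suppose that $2^\alpha j\equiv-2^\beta\ell\pmod{2^{2m}-1}$. Note that $1\le j,\ell<2t<2^m$. Represent nonzero residues by their binary expansions with $2m$ digits. Multiplication by two shifts the digits cyclically, and negation complements them. If $w(\cdot)$ denotes the number of digits equal to one, we obtain $w(j)+w(\ell)=2m$. But $2^{w(j)}\le j+1\le2t$, and likewise for $\ell$. Hence $2^{2m}\le(2t)^2$, contrary to the assumption $2^m>2t$. So every sum vanishes, which completes the proof. \qed

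\end{document}
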